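\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{open}{Open Problem}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Planar Flows and Planar Minimally Rigid Graphs\\ in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a flow with prescribed supplies in a planar graph with
unit capacities can be found, or shown not to exist, in linear time.
In particular, the perfect matching problem for bipartite planar
graphs has a linear time algorithm. The previous bound was
$O(n\log n)$. We also prove that minimal rigidity of a planar graph
amounts to the solvability of two such flow problems. This gives the
linear time test for planar Laman graphs that Haas et al.\ asked for
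in 2003. Finally, we answer their question about Henneberg steps: in
any Laman graph, after preprocessing, each step can be reversed in
$O(\log^2 n)$ time. As a consequence, a planar Laman graph can be
drawn as a pointed pseudo-triangulation with $O(n\log^2 n)$
operations.
\end{abstract}

\section{Introduction}

Haas et al.~\cite{haas} proved that the graphs of pointed
pseudo-triangulations are exactly the planar minimally rigid graphs.
They asked whether these graphs can be {\it recognized in linear
time}, and how quickly they can be taken apart and drawn. We answer
the first question affirmatively. The main obstacle is a problem that
reaches well beyond rigidity, that of finding a {\it perfect matching
in a bipartite planar graph}. Our main result solves it in linear
time, together with all planar flow problems with prescribed supplies
and linear total capacity.

\head{Novelty.} By duality, a planar flow problem is a shortest path
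problem with negative lengths. The fastest algorithms for it cut the
graph into pieces and work with the distances between the boundary
vertices of each piece. This table of distances is as large as the
piece itself. We show that when the capacities are small, the table
can be replaced by a {\it non-planar} graph that is {\it polynomially
smaller} than the piece. The saving pays for all the logarithmic
factors of a general purpose shortest path algorithm.

\head{Proof Techniques and Algorithmic Results.} Besides this
compression, we use two certificates of minimal rigidity. The first is
{\it static} and specific to plane graphs. It consists of two
orientations with prescribed degrees, and it gives the recognition
algorithm. The second is {\it dynamic} and applies to all graphs. It
is a two-colored ordering of the edges, which can be repaired by a
bounded number of changes when a vertex of degree three is removed. It
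gives the drawing algorithm.

\head{Flows and Laman Graphs.} Consider a directed graph with an
integer {\it capacity} $u_e\ge0$ on each arc and an integer {\it
supply} $\beta(v)$, of either sign, at each vertex. A {\it feasible
flow} assigns integers $0\le x_e\le u_e$ to the arcs so that the net
outflow at each $v$ is $\beta(v)$.

A graph with $n\ge2$ vertices is a {\it Laman graph} if it has $2n-3$
edges and no set of $k\ge2$ vertices spans more than $2k-3$ of them.
These are the generically minimally rigid graphs in the plane
\cite{laman}. A {\it pointed pseudo-triangulation} is a non-crossing
straight-line drawing with convex outer boundary, in which each
bounded face is a simple polygon with exactly three convex angles and
each vertex has an angle larger than $\pi$.

\head{Historical Perspective.} Miller and Naor \cite{mn} reduced
planar feasible flows, and hence bipartite planar perfect matchings,
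to shortest paths in the dual graph. The resulting time bound was
lowered from $O(n^{3/2})$ to $O(n\log^3n)$ by Fakcharoenphol and Rao
\cite{fr}, to $O(n\log^2n/\log\log n)$ by Mozes and Wulff-Nilsen
\cite{mw}, and to $O(n\log n)$ by Karczmarz \cite{kar}. The last bound
is the best we are aware of. For a single source and a single sink
with unit capacities, Eisenstat and Klein \cite{ek} gave a linear time
algorithm.

Rollin, Schlipf and Schulz \cite{rss} recognize planar Laman graphs in
$O(n\log^3n)$ time, using a flow computation followed by connectivity
tests. A Henneberg construction, which builds a Laman graph one vertex
at a time, can be computed in $O(n^2)$ time \cite{bereg05}. See
\cite{dk} for difficulties that arise in computing one from a
hierarchical certificate. The faster of the two embedding algorithms
in \cite{haas} solves a linear system and takes $O(n^{3/2})$
arithmetic operations, or $O(n^{1.19})$ with fast matrix
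multiplication.

\head{Main Result.} All our algorithms are deterministic.

\begin{theorem}[Main Theorem]\label{thm:main}
In a planar directed graph with $n$ vertices, $m$ arcs and total
capacity $U$, one can find a feasible flow, or decide that there is
none, in $O(n+m+U)$ time.
\end{theorem}

\begin{cor}\label{cor:orient}
Each of the following can be found in linear time, or shown not to
exist:
\begin{itemize}
\item[(i)] an orientation of a planar graph with prescribed
out-degrees;
\item[(ii)] a subgraph of a bipartite planar graph with prescribed
degrees, and in particular a perfect matching.
\end{itemize}
\end{cor}

For (i), start from any orientation and let $x_e=1$ mean that $e$ is
reversed. For (ii), direct all edges from one side to the other and
let $x_e=1$ mean that $e$ is chosen. Instances of (ii) include tiling
a polyomino with holes by dominoes, and the angle assignment that
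decides upward planarity for a fixed plane embedding \cite{bdlm}.

The next two theorems answer Open Problems 3 and 4 of \cite{haas}. We
follow the numbering of its arXiv version.

\begin{theorem}\label{thm:laman}
Planar Laman graphs can be recognized in linear time.
\end{theorem}

\begin{theorem}\label{thm:henneberg}
A Henneberg construction of a Laman graph on $n$ vertices can be
computed in $n^{1+o(1)}$ time, and in $O(n\log^2n)$ time if the graph
is planar. A plane Laman graph can be drawn as a pointed
pseudo-triangulation with $O(n\log^2n)$ operations, of which only
$O(n)$ are arithmetic operations on coordinates.
\end{theorem}

The last bound is one logarithmic factor short of the $O(n\log n)$
conjectured in \cite{haas}.

\head{Organization.} Section~\ref{sec:prelim} fixes the terminology
and states the two external results used for the Main Theorem, which
is proved in Section~\ref{sec:main}. Section~\ref{sec:laman} contains
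the proof of Theorem~\ref{thm:laman}, and Section~\ref{sec:henneberg}
that of Theorem~\ref{thm:henneberg}. Section~\ref{sec:open} lists some
remaining questions.

\section{Preliminaries}\label{sec:prelim}

\noindent{\bf Model of Computation.} We use a RAM with words of
logarithmic length. Plane embeddings are computed in linear time
\cite{ht}. Coordinates of drawings occur only in
Theorem~\ref{thm:henneberg}. As in \cite{haas}, an arithmetic
operation on them counts as one step.

\head{Networks and Potentials.} Each edge has two {\it darts} $d$ and
$\bar d$, one in each direction. A {\it network} is a plane multigraph
with an integer {\it length} $\ell(d)$ on each dart, such that the
{\it width} $\ell(d)+\ell(\bar d)$ of each edge is non-negative. The
{\it weight} of a network is its number of vertices and edges plus the
sum of its widths. We write $\dist(u,v)$ for the directed distance
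from $u$ to $v$.

A {\it potential} of a network, or of any directed graph with integer
lengths, is an integer function $\phi$ on the vertices such that
\[
\phi(v)-\phi(u)\le\ell(uv)\qquad\text{for every dart or arc }uv.
\]
A potential exists if and only if there is no negative cycle. To {\it
solve} a network means to find a potential or to report that there is
none.

{\it Shifting} by an integer function $\phi$ replaces $\ell(uv)$ by
$\ell(uv)+\phi(u)-\phi(v)$. It preserves widths and shortest paths.
After shifting by a potential, every length lies between $0$ and the
width of its edge. Dijkstra's algorithm with buckets then runs in time
linear in the weight.

A connected network of weight $w$ can be {\it normalized} in $O(w)$
time, as follows. Shift so that the darts of a spanning tree that
point away from its root have length $0$. All paths in the tree now
have length between $0$ and $w$, so a dart of length less than $-w$
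closes a negative cycle. If there is no such dart, all lengths lie in
$[-w,2w]$.

\head{Divisions.} A {\it triangulation} is a simple plane graph all of
whose faces are triangles. A {\it hole} of a subgraph is a face of the
subgraph that is not a face of the triangulation.

\begin{theorem}[Klein, Mozes and Sommer \cite{kms}]\label{thm:division}
Given a triangulation with $n$ vertices and a number $r\le n$ larger
than an absolute constant, one can find in $O(n)$ time a family of
$O(n/r)$ connected subgraphs, called {\em pieces}, which cover all the
edges. Each piece has $O(r)$ vertices and $O(1)$ holes, with
$O(\sqrt r)$ vertices on its holes. Every vertex that it shares with
another piece lies on one of its holes.
\end{theorem}

The edges along the holes of a piece form a simple planar graph. Hence
the boundary walks of the holes have $O(\sqrt r)$ edges in total.

\head{Negative Lengths.} The following theorem is due to Bernstein,
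Nanongkai and Wulff-Nilsen \cite{bnw} for expected running time. The
deterministic version is due to Haeupler, Jiang and Saranurak
\cite{hjs} and to Li \cite{li}.

\begin{theorem}\label{thm:negative}
There is a constant $c\ge1$ with the following property. In any
directed graph with at most $m$ vertices and arcs, and with integer
lengths of absolute value at most $W$, one can find a potential or
detect a negative cycle in $O(m\log^c(mW))$ time.
\end{theorem}

\section{Main result: Planar Flows via Sparse Distance Graphs}
\label{sec:main}

The Main Theorem follows from three lemmas. Lemma~\ref{lem:bisector}
restricts the behavior of distances along a face.
Lemma~\ref{lem:distance} computes the boundary distances of a piece in
linear time. Lemma~\ref{lem:reduction} compresses these distances and
reduces a network to exponentially smaller ones.

\subsection{Distances along a face}

We begin with a standard fact.

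\begin{lemma}[The Bisector Lemma]\label{lem:bisector}
Consider a connected plane graph with real dart lengths and no
negative cycle. Let $t_1,\dots,t_b$ appear in this order on the
boundary walk of a face. For any vertices $u,v$ and any real $\gamma$,
the indices $j$ with
\[
\dist(u,t_j)-\dist(v,t_j)>\gamma
\]
form a cyclic interval, possibly empty or full. The same holds for
$\dist(t_j,u)-\dist(t_j,v)$.
\end{lemma}

\begin{proof}
Put $g(x)=\dist(u,x)-\dist(v,x)$. If $y$ lies on a shortest path from
$u$ to $x$, the triangle inequality gives $g(y)\le g(x)$. So the
vertices with $g\le\gamma$ induce a connected or empty subgraph.
Shortest paths from $v$ show the same for the vertices with
$g>\gamma$. Two disjoint connected subgraphs cannot alternate around a
face. For the last statement, exchange the lengths of the two darts of
every edge.
\end{proof}

The next lemma is essentially the multiple-source shortest path
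algorithm of Eisenstat and Klein \cite{ek}. We need it for asymmetric
lengths and for targets on several faces, so we include a proof. It
moves the source continuously, as in \cite{cce}, and breaks ties as in
\cite{efl}.

\begin{lemma}[The Distance Lemma]\label{lem:distance}
Let $P$ be a connected network of weight $w$, given with a potential.
Suppose that $b$ vertices, lying on $O(1)$ faces, are marked. Then all
distances between marked vertices can be computed in $O(w+b^2)$ time.
\end{lemma}

\begin{proof}
Shift by the potential. Contract the strongly connected components of
the darts of length $0$, and delete all loops. This preserves
distances, and the marked vertices still lie on $O(1)$ faces. Every
directed cycle now has positive length, including the cycles
$d\bar d$. We may assume that an edge remains. It suffices to find the
distances from the marked vertices on one face $\rho$ to all marked
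vertices.

\smallskip\noindent{\it Moving the source.}
Let $s_0,s_1,\dots,s_k=s_0$ be the boundary walk of $\rho$. Put a new
vertex $o$ in $\rho$ and join it to $s_0$ by a {\it spoke}. Darts
entering $o$ have infinite length. {\it Phase} $i$ moves the spoke
from $s_i$ to $s_{i+1}$. It starts by adding a new spoke $os_{i+1}$,
longer than the old one by $\ell(s_is_{i+1})+1$. This cuts a
triangular face $\tau$ off $\rho$. We choose the direction of the walk
so that $\tau$ is on the right of $os_{i+1}$.

A {\it push} shortens the new spoke by $1$. We push until the new
spoke is shorter than the old one by $\ell(s_{i+1}s_i)+1$, and then
delete the old spoke. Thus a spoke lies on no shortest path from $o$
when it is added in a phase or deleted. There are $O(w)$ pushes in
all.

\smallskip\noindent{\it Breaking ties.}
We read an antisymmetric function on darts as a flow in the dual
graph, which crosses each dart from right to left. Using a dual
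spanning tree, choose such a function $z$ with net outflow $1$ at
every face other than $\rho$. Extend $z$ to each new spoke so that
this also holds at $\tau$. The {\it perturbed lengths} are
$\ell+\eps z$, for a sufficiently small $\eps>0$. In particular,
$\eps$ times the number of faces is less than $1/2$.

We maintain a shortest path tree $T$ from $o$ for the perturbed
lengths. The initial tree is found in $O(w)$ time: the darts on
unperturbed shortest paths form an acyclic graph, and we compute
shortest paths with respect to $z$ in that graph. The edges outside
$T$ form a spanning tree $T^*$ of the dual graph, which we root at
$\rho$. We store the parent edge of each vertex in $T$ and of each
face in $T^*$.

The {\it slack} of a dart $uv$ is its length, plus the length of the
tree path to $u$, minus the length of the tree path to $v$. The tree
is a shortest path tree as long as all perturbed slacks are
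non-negative. We store only the unperturbed slacks $\sigma(d)$, which
are non-negative integers or infinite. Adding or deleting a spoke
takes constant time. Indeed, at that moment the spoke is the parent
edge of $\tau$, and a new spoke has slack $\sigma(s_is_{i+1})+1$.

\smallskip\noindent{\it One push.}
Shorten the new spoke by an amount $t$ that grows from $0$ to $1$. For
an edge outside $T$, let $d$ be its dart with the parent face on the
left, and let $S(d)$ be the set of faces below this edge in $T^*$. The
perturbed slack of $d$ is
\begin{equation}\label{eq:slack}
\sigma(d)+\eps|S(d)|-
\begin{cases}t&\text{if }\tau\in S(d),\\0&\text{otherwise.}\end{cases}
\end{equation}
To see this, note that the difference between perturbed and
unperturbed slack is a dual flow that vanishes on $T$. Its outflow is
$\eps-t$ at $\tau$, and $\eps$ at the other faces except $\rho$.

So the darts with decreasing slack are those with $\tau\in S(d)$. They
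form the path $Q$ from $\tau$ to $\rho$ in $T^*$. In primal terms, $Q$
consists of the new spoke alone if this spoke is not in $T$. Otherwise
$Q$ consists of the non-tree darts that leave the subtree below the
new spoke.

The numbers $|S(d)|$ increase strictly along $Q$. We visit the darts
of $Q$ in order. The dart $d=uv$ is visited at time $t=\eps|S(d)|$,
when its perturbed slack comes down to the integer $\sigma(d)$.
\begin{itemize}
\item If $\sigma(d)>0$, we leave $T$ as it is and call $d$ the {\it
current} dart.
\item If $\sigma(d)=0$, we let $d$ replace the parent dart $e$ of $v$
in $T$. By the primal description of $Q$, the vertex $u$ is not a
descendant of $v$, so $T$ remains a tree. No slack changes. In $T^*$
the edge of $e$ replaces that of $d$, and has the same set of faces
below it. The dart $\bar e$ lies on the new path $Q$ and has
$\sigma(\bar e)=\ell(e)+\ell(\bar e)>0$. It becomes the current dart.
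\end{itemize}
In both cases we go on to the dart that follows the current one on
$Q$. A dart that precedes the current one has $\eps|S|<t$ and
non-negative perturbed slack, so it has $\sigma\ge1$. The current dart
has $\sigma\ge1$ too. By \eqref{eq:slack}, no perturbed slack becomes
negative before the next visit, or before $t=1$ if the current dart is
the last one of $Q$.

Each visit takes constant time. While the push is in progress, we
store $T^*$ minus the current edge as two trees, rooted at $\tau$ and
at $\rho$. The first dart visited is on the parent edge of $\tau$.
Afterwards, if $x\ne\rho$ is the face to the left of the current dart,
the next dart is on the parent edge of $x$. When we visit it, we reset
the parent edge of $x$ to the edge that was current until then. No
other dual pointer changes, in either case above.

When $x=\rho$, we follow the pointers from the current dart back to
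$\tau$. This traverses the final path $Q$. On the way we reverse the
pointers, decrease $\sigma$ by $1$ on the darts of $Q$, and increase
it by $1$ on their reverses. This completes the push.

\smallskip\noindent{\it Counting the steps.}
Both spokes separate $\tau$ from $\rho$, so they cause $O(1)$ work per
push. Let $d=uv$ be a dart of $P$, and let $f$ be its perturbed slack
as a function of time, over all phases. This function is continuous
and lies between $0$ and the width of the edge. When $d$ is visited,
$f$ comes down to an integer from above. When $d$ lies on the final
path of a push, $f$ comes down to the half-integer $\sigma(d)-1/2$
during that push, by \eqref{eq:slack}. It remains to show that $f$
comes down to any given value $\gamma$ at most once.

Within a phase, the perturbed distance from $o$ to a vertex $y$ has
the form $\min(A_y,B_y-\theta)$, where $\theta$ is the total
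shortening so far. The difference of two such functions is monotone in
$\theta$, so $f$ is monotone within each phase. Between phases, $f$
equals a constant plus $\dist(s_i,u)-\dist(s_i,v)$, measured with
perturbed lengths. By Lemma~\ref{lem:bisector}, at most one phase
starts with $f>\gamma$ and ends with $f\le\gamma$. This proves the
claim, and the total work is $O(w)$.

\smallskip\noindent{\it Reading off the distances.}
Fix a minimal subtree of $P$ that contains the marked vertices. Cut it
at the marked and the branching vertices into $O(b)$ paths, orient
each of them, and maintain the sum of $\ell-\sigma$ along each. This
costs constant time per change of $\sigma$. Between phases, when the
spoke is at $s_i$, the sum along a path from $u$ to $v$ equals
$\dist(s_i,v)-\dist(s_i,u)$. So the first time the spoke is at a
marked vertex, we read its distances to all marked vertices in $O(b)$
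time.
\end{proof}

\subsection{Reducing to small networks}

\begin{lemma}[The Reduction Lemma]\label{lem:reduction}
Let $H$ be a network of weight $w\le N$, where $N$ is large. With
$O(w)$ additional work, solving $H$ reduces to solving a family of
networks of total weight $O(w)$, each of weight $O(\log^{8c}N)$.
\end{lemma}

\begin{proof}
We may assume that $H$ is connected and normalized, and has an edge.
Replace each edge, of width $\omega$ say, by a path with $\omega$
edges of width $1$ and three edges of width $0$, keeping the total
length in both directions. Now $H$ is simple, its widths are at most
$1$, and its weight is $O(w)$. Put
\[
\lambda=\lceil\log^cN\rceil,\qquad r=\lambda^8 .
\]
If $H$ has at most $r$ vertices, there is nothing to prove.

\smallskip\noindent{\it Filling the faces.}
We extend $H$ to a triangulation $H'$ in which large faces are
expensive to cross. The new edges carry no lengths.

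Let $v_1,\dots,v_k$ be the boundary walk of a face. Draw a new cycle
$y_1,\dots,y_k$ inside the face, and join $y_j$ to $v_j$ and
$v_{j+1}$. If $k<3\lambda$, join this cycle to a central vertex.
Otherwise, split it into $q=\lfloor k/\lambda\rfloor$ arcs of at most
$2\lambda$ vertices, and draw $\lambda$ further nested cycles of $q$
vertices each. Join the $a$-th vertex of the first of these to the
$a$-th arc and to the first vertex of the next arc. Join the $a$-th
vertex of each later cycle to the vertices $a$ and $a+1$ of the
previous cycle. Finally, join the innermost cycle to a central vertex.
We have added $O(k)$ vertices, so $H'$ has size $O(w)$.

An {\it excursion} is a walk in $H'$ whose ends are in $H$ and whose
other vertices are not. A single edge of $H$ is an excursion. Call an
excursion {\it short} if it has at most $\lambda$ edges. In a face
with $k\ge3\lambda$, a short excursion cannot reach the central
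vertex, and each of its steps changes the index $a$ by at most one.
Its ends are therefore at most $2\lambda(\lambda+1)+1$ steps apart
along the face. Hence, in all cases:
\begin{itemize}
\item[$(*)$] The ends of a short excursion are joined by a walk in $H$
with at most $4\lambda^2$ edges, which can be found in $O(\lambda^2)$
time.
\end{itemize}

\smallskip\noindent{\it The small networks.}
Divide $H'$ into $O(w/r)$ pieces by Theorem~\ref{thm:division}. Fix a
piece and walk around its holes. The visits to vertices of $H$ are the
{\it ports} of the piece. Consecutive ports are joined by excursions.
The walks have $O(\lambda^4)$ edges, so there are $O(\lambda^4)$
ports, and only $O(\lambda^3)$ of these excursions are not short.

Let $P$ consist of the vertices and edges of $H$ that lie in the
piece, with one more edge for each short excursion between consecutive
ports at distinct vertices. We draw this edge in the hole, alongside
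the excursion. Its two darts receive the lengths of the walk in $(*)$
and of its reverse, so its width is at most $4\lambda^2$. Thus $P$ is
a network of weight $O(r+\lambda^6)=O(r)$, possibly disconnected.

These networks $P$ form the required family. A potential of $H$
restricts to a potential of each $P$. So if some $P$ has no potential,
neither has $H$. Assume from now on that each $P$ comes with a
potential.

Let $C$ be a component of $P$. The ports of a given hole that belong
to $C$ lie, in their cyclic order, on one face of $C$. Applying
Lemma~\ref{lem:distance} to each component, we find all finite
distances between ports of $P$ in $O(r)$ time.

\smallskip\noindent{\it The sparse distance graph.}
Cut the sequence of ports of each hole into {\it blocks} of at most
$\lambda$ consecutive ports, so that only short excursions occur
within a block. This can be done with $O(\lambda^3)$ blocks. Fix a
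block $I$. It lies in one component $C$ of $P$. Fix also a hole, and
let $t_1,\dots,t_b$ be its ports in $C$.

For consecutive ports $s,s'$ of $I$, the integers
\[
\dist_P(s',t_j)-\dist_P(s,t_j),\qquad j=1,\dots,b,
\]
lie in an interval of length $4\lambda^2$. By
Lemma~\ref{lem:bisector}, this sequence crosses each threshold at most
twice. So it changes value at most $8\lambda^2$ times. Cut the list
$t_1,\dots,t_b$ wherever such a change occurs for some consecutive
pair of $I$. This produces $O(\lambda^3)$ intervals. For each interval
$J$, choose $s_0\in I$ and $t_0\in J$. Summing over consecutive pairs
shows that $\dist_P(s,t)-\dist_P(s_0,t)$ does not depend on $t\in J$.
That is,
\begin{equation}\label{eq:additive}
\dist_P(s,t)=\dist_P(s,t_0)+\bigl(\dist_P(s_0,t)-\dist_P(s_0,t_0)\bigr)
\end{equation}
for all $s\in I$ and $t\in J$.

Create a new vertex $h$ for the pair $(I,J)$. Add an arc $sh$ for each
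$s\in I$ and an arc $ht$ for each $t\in J$, with the two summands of
\eqref{eq:additive} as their lengths. One block and one hole
contribute $O(\lambda\cdot\lambda^3)$ arcs of the first kind and
$O(\lambda^4)$ of the second. So the piece contributes $O(\lambda^7)$
arcs. They are found in $O(r)$ time by scanning the table of
distances.

Let $E$ be the union of these directed graphs over all pieces, where
each port is identified with its vertex of $H$. It has $O(w/\lambda)$
arcs, and its lengths are bounded by a polynomial in $N$. By the
choice of $\lambda$, Theorem~\ref{thm:negative} solves $E$ in $O(w)$
time.

\smallskip\noindent{\it Recovering a potential.}
Every cycle of $E$ is made up of paths $s\to h\to t$, each of length
$\dist_P(s,t)$ for some $P$. If $H$ has a potential $\phi$, such a
path has length at least $\phi(t)-\phi(s)$, and $E$ has no negative
cycle.

Conversely, let $\psi$ be a potential of $E$. By \eqref{eq:additive},
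we have $\psi(t)-\psi(s)\le\dist_P(s,t)$ for any two ports in a
component $C$ of a network $P$. Therefore
\[
\phi(v)=\min\{\psi(s)+\dist_P(s,v): s\text{ is a port in }C\}
\]
is a potential of $C$ that agrees with $\psi$ at the ports. On a
component without ports we keep the given potential. The networks $P$
cover $H$ and share only vertices at ports, so these functions combine
into a potential of $H$.

To compute $\phi$ on $C$, shift by the given potential of $P$. The
starting values at the ports then differ by at most the weight of $C$,
and one run of Dijkstra's algorithm with buckets suffices. This takes
$O(w)$ time in all.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $N=n+m+U$. We may assume that the graph is connected and embedded,
that the supplies sum to zero, and that none exceeds $U$ in absolute
value. We first apply the reduction of \cite{mn}. Ignoring the bounds,
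route the supplies along a spanning tree, and call the result $x^0$.
The integer flows with the same supplies are exactly those of the form
\[
x_e=x^0_e+\phi(\text{face left of }e)-\phi(\text{face right of }e),
\]
for integer functions $\phi$ on the faces. Give the dual dart that
crosses $e$ from right to left the length $u_e-x^0_e$, and give its
reverse the length $x^0_e$. Then $x$ is feasible if and only if $\phi$
is a potential. The dual edge has width $u_e$, so the dual network has
weight $O(N)$.

Apply Lemma~\ref{lem:reduction} to this network. Apply it again to
each of the resulting networks, with $O(\log^{8c}N)$ in place of $N$.
After $O(N)$ work we are left with networks of total weight $O(N)$,
each of weight $O((\log\log N)^{8c})$.

Split these into components, normalize them, and number the vertices
of each from $1$ on. The list of edges and lengths of a component then
takes $o(\log N)$ bits. There are $N^{o(1)}$ such lists, so we can
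solve all of them in advance with the Bellman--Ford algorithm in
$o(N)$ time. Each component is then solved by table look-up, in time
linear in its size.
\end{proof}

\section{Laman graphs and pairs of orientations}\label{sec:laman}

In this section we reduce the Laman condition for a plane graph to two
instances of Corollary~\ref{cor:orient}(i).

Let $G$ be a simple $2$-connected plane graph. Following \cite{haas},
a {\it pointed combinatorial pseudo-triangulation} ({\it pointed cpt})
of $G$ labels each angle {\it big} or {\it small}, so that each vertex
has exactly one big angle, each bounded face has exactly three small
angles, and the outer face has no small angle. Every plane Laman graph
has a pointed cpt \cite[Theorem 4.2]{haas}, but so do some other
graphs. One more orientation is enough to exclude those.

\begin{theorem}\label{thm:two}
Let $G$ be a simple $2$-connected plane graph with $n$ vertices and
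$2n-3$ edges, and let $st$ be an edge of its outer face. Then $G$ is a
Laman graph if and only if both of the following hold:
\begin{itemize}
\item[(i)] $G$ has a pointed cpt;
\item[(ii)] $G-st$ has an orientation in which $s$ and $t$ have
out-degree $0$ and all other vertices have out-degree $2$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $G$ be Laman. We have just recalled (i). The Laman counts show
that each vertex set $X$ spans at most $2|X\setminus\{s,t\}|$ edges of
$G-st$, with equality for the set of all vertices. This is Hall's
condition for assigning each edge to one of its ends as (ii) requires.

Conversely, assume (i) and (ii), and suppose that $G$ is not Laman.
Let $X$ be a minimal set of at least two vertices that spans at least
$2|X|-2$ edges. Since $G$ is simple, $|X|\ge4$. The induced subgraph
$G[X]$ is $2$-connected. Otherwise its edges would be covered by two
smaller sets of at least two vertices, with sizes adding up to
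$|X|+1$, and there would be at most $2|X|-4$ of them.

Let $K$ be the outer cycle of $G[X]$, and let $b$ be its length. Let
$D$ be the part of $G$ on and inside $K$, with $k$ vertices and $e$
edges. A vertex of $D$ outside $X$ lies strictly inside $K$, so it is
neither $s$ nor $t$. Its two outgoing edges in (ii) belong to $D$ but
not to $G[X]$. Therefore
\[
e\ge(2|X|-2)+2(k-|X|)=2k-2 .
\]
On the other hand, $D$ has $e-k+1$ bounded faces, which are faces of
$G$ and have $2e-b$ angles in total. In (i), each of these faces has
three small angles, and each of the $k-b$ vertices inside $K$ has its
big angle in one of them. Therefore
\[
2e-b\ge3(e-k+1)+(k-b),
\]
that is, $e\le2k-3$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:laman}]
A Laman graph with $n\ge3$ vertices is simple and $2$-connected, and
has $2n-3$ edges. We check these properties and compute a plane
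embedding in linear time. Condition (ii) is an orientation problem in
$G-st$. Condition (i) is an orientation problem in the planar graph
that has one edge for each angle of $G$, joining its vertex to its
face. Big angles point towards the face and small angles towards the
vertex. The prescribed out-degrees are $1$ for vertices, $3$ for
bounded faces and $0$ for the outer face. Corollary~\ref{cor:orient}(i)
decides both conditions.
\end{proof}

\section{Henneberg constructions and pseudo-triangular embeddings}
\label{sec:henneberg}

A {\it Henneberg construction} builds a Laman graph from a single
edge. Each step either adds a vertex of degree $2$, or subdivides an
edge and joins the new vertex to a third vertex. To find such a
construction, one repeatedly deletes a vertex of degree $2$ or $3$.
For degree $3$, one must decide which two neighbors can be joined so
that the graph stays Laman. We maintain a certificate that makes this
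decision. Lemma~\ref{lem:schedule} constructs it and
Lemma~\ref{lem:repair} updates it. Neither lemma uses planarity.

\head{Schedules.} Suppose that the edges of a multigraph are linearly
ordered and colored red and black. An edge is {\it good} if its ends
are joined neither by a red path of earlier edges nor by a black one.
A {\it schedule} is an ordering and coloring in which all edges are
good. This is a reformulation of the tree decompositions of Crapo
\cite{crapo} and the red-black hierarchies of Bereg \cite{bereg05}.

In a schedule, each color class is a forest. Suppose that a set of $k$
vertices spans some edges, and consider the last of them. The others
form two disconnected forests on this set. So the set spans at most
$2(k-2)+1=2k-3$ edges. In particular, {\it a multigraph with $2n-3$
edges that has a schedule is a Laman graph}. The converse, with a fast
construction, is essentially contained in \cite{bereg07,dk}.

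\begin{lemma}[The Schedule Lemma]\label{lem:schedule}
Given a Laman graph $G$, an edge $st$, and an orientation as in
Theorem~\ref{thm:two}(ii), one can find a schedule of $G$ in
$O(n\log n)$ time.
\end{lemma}

\begin{proof}
Add two arcs from $t$ to $s$ to the orientation. The underlying graph
is $G$ with $st$ doubled, and each non-empty set $X$ spans at most
$2|X|-2$ of its edges. So at least two arcs leave $X$ if $s\notin X$.
By Edmonds' branching theorem \cite{edmonds}, the arcs split into two
spanning trees directed towards $s$. Tarjan's algorithm \cite{tarjan}
finds them within $O(n\log n)$ time. Color them red and black.

Delete the extra copy of $st$. Then, as long as possible, delete an
edge whose ends lie in different components of the remaining forest of
the other color. When this stops, the two forests have the same
components. A component with $k\ge2$ vertices would span $2k-2$ edges
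of $G$, so no edges remain. The reverse order of deletion is a
schedule.

To find deletable edges, label each vertex by its red and its black
component. After a deletion, explore the two new components in
parallel until the smaller one is exhausted. Relabel its vertices and
inspect their edges of the other color. Each vertex is relabeled
$O(\log n)$ times, which gives the time bound.
\end{proof}

\begin{lemma}[The Repair Lemma]\label{lem:repair}
Let $G$ have a schedule, and let $v$ be a vertex of degree $3$. By
deleting and inserting $O(1)$ edges in this schedule, one obtains a
schedule of $G-v$ together with a new edge between two neighbors of
$v$.
\end{lemma}

\begin{proof}
If the three edges at $v$ have the same color, recolor the last one.
All edges stay good: a monochromatic path that uses the recolored edge
ends at $v$, and no later edge is incident to $v$. So we may assume
that $va$ and $vb$ are red and $vc$ is black.

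Form $G'$ by deleting $v$ and putting a {\it provisional} red edge
$ab$ in the place of the later of $va$ and $vb$. At each place in the
order, two vertices other than $v$ are joined by earlier edges of a
given color in $G'$ exactly when they are in $G$. So all edges of $G'$
are good, except perhaps the provisional one. No red path joins $a$ to
$b$ in $G-v$. If no black path joins them before the provisional edge,
we are done.

Otherwise, $a$ and $b$ are joined in both colors from the provisional
edge on, and their roles are symmetric. Just after that edge, $c$ is
not yet joined to them in both colors. Indeed, the last edge at $v$ is
good in $G$. If it is $vc$, then $c$ is not joined to them in red. If
it is $va$ or $vb$, then $c$ is not joined to them in black.

Let $g$ be the first edge of $G'$ after which $c$ is joined to $a$ in
both colors. If there is none, let $g$ be a dummy element at the end
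of the order. In either case $g$ comes after the provisional edge. Now
delete the provisional edge. Let $A$, $B$ and $C$ be the components of
$a$, $b$ and $c$ in the forest of red edges before $g$. Then $A\ne B$.

All insertions below are made immediately before $g$, in the order
stated. The earlier edges therefore stay good.

\smallskip\noindent{\it Case 1: $c$ is not joined to $a$ in black
before $g$.} Then $g$ is black or the dummy. By symmetry we may assume
that $c\notin A$. Insert $ac$ in red. This edge is good. If $g$ is not
the dummy, then $c\in B$. So the components before $g$ are again those
of $G'$ in both colors, and all edges from $g$ on are good.

\smallskip\noindent{\it Case 2: $a$, $b$ and $c$ are joined in black
before $g$.} Then $A$, $B$ and $C$ are distinct. Unless $g$ is the
dummy, it is red, and by symmetry we may assume that it joins $B$ to
$C$. The black path from $b$ to $c$ has an edge $f$ with exactly one
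end in $B$. Delete $f$. This separates $b$ from $c$ in black. There
are three possibilities.
\begin{itemize}
\item[(a)] The other end of $f$ is in $A$. Insert $f$ in red, and then
$bc$ in black.
\item[(b)] The other end of $f$ is not in $A$, and $a$ is now
separated from $b$ in black. Insert $ab$ in red, and then $f$ in
black.
\item[(c)] The other end of $f$ is not in $A$, and $a$ is now
separated from $c$ in black. Insert $ac$ in red, and then $f$ in
black.
\end{itemize}
Each inserted edge joins the two black components created by the
deletion of $f$, and only the second one merges them. Each also joins
distinct red components. For the first edge this is clear. The second
joins $A\cup B$ to $C$ in (a), leaves $A\cup B$ in (b), and leaves $B$
in (c). So the inserted edges are good.

In (a) and (b), the components before $g$ are those of $G'$ in both
colors. In (c) this holds for the black components. If $g$ is not the
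dummy, it joins the distinct red components $B$ and $A\cup C$, so it
is good, and after it the red components also agree with those of
$G'$. Hence all remaining edges are good.
\end{proof}

\head{Algorithmic analysis.} We keep the order in a list that supports
insertions, deletions and comparisons in constant time \cite{ds}. We
keep the two forests as dynamic trees \cite{st}. In $O(\log n)$
amortized time these can link, cut, find the latest edge on a path, or
find the $j$-th vertex on a path. Stored maxima stay valid, because
the relative order of the edges that are not touched never changes.

Two vertices are joined in a given color before $g$ exactly when they
lie in one tree of that color and the latest edge between them
precedes $g$. The edge $g$ is the latest edge on the red and black
paths from $a$ to $c$ in $G'$, or the dummy if one of these paths does
not exist. The edge $f$ is found by bisecting the black path from $b$
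to $c$, always keeping a part with exactly one end in $B$. This takes
$O(\log n)$ queries, and everything else takes $O(1)$. One application
of Lemma~\ref{lem:repair} thus costs $O(\log^2n)$ amortized time.

\begin{proof}[Proof of Theorem~\ref{thm:henneberg}]
The orientation of Theorem~\ref{thm:two}(ii) exists for every Laman
graph and every edge $st$, since its construction did not use
planarity. For planar graphs it is found in linear time by
Corollary~\ref{cor:orient}. In general it is a maximum flow problem
with $O(n)$ arcs and total capacity $O(n)$, which takes $n^{1+o(1)}$
time \cite{brand}. Lemma~\ref{lem:schedule} then gives a schedule.

We keep a list of the vertices of degree at most $3$. It is never
empty, since the average degree is less than $4$. While more than two
vertices remain, the minimum degree is at least $2$. We delete a
vertex of degree $2$, or remove one of degree $3$ by
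Lemma~\ref{lem:repair}. Each new graph has a schedule and the right
number of edges, so it is Laman. Read backwards, these steps form a
Henneberg construction. They take $O(n\log^2n)$ time.

For the drawing we use two results of \cite[Section 3.1]{haas}. First,
adding three vertices reduces the problem to a plane Laman graph whose
outer face is a triangle (Lemma 3.3 there). Second, given a plane
Henneberg construction that starts from the outer triangle and inserts
only interior vertices, a pointed pseudo-triangular drawing is
obtained with a constant number of operations per step (Lemma 3.6
there, and the analysis that follows it).

Our procedure supplies such a construction. If $k\ge4$ vertices
remain, the degrees of the three outer ones add up to at least $7$.
The interior degrees then add up to at most $4k-13<4(k-3)$, so we can
always remove an interior vertex. We draw the new edge along two of
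the deleted edges, which updates the plane embedding in constant time.
\end{proof}

\section{Conclusions and Open Problems}\label{sec:open}

Feasible flows in planar graphs of linear total capacity, perfect
matchings in bipartite planar graphs, and the Laman condition for
planar graphs can all be handled in linear time. Our methods leave two
directions open.

\head{Maximum matchings and rigid graphs.} The passage to the dual
graph requires the supplies to be known in advance. So the Main
Theorem does not produce a maximum matching when there is no perfect
one. A similar difficulty arises for rigid planar graphs with more
than $2n-3$ edges, where one must choose which vertices receive a big
angle.

\begin{open}
Can a maximum matching in a bipartite planar graph be found in linear
time? Can generic rigidity of an arbitrary planar graph be decided in
linear time?
\end{open}

\head{Faster embeddings.} The only part of our drawing algorithm that
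exceeds $O(n\log n)$ is the search for the edge $f$ in
Lemma~\ref{lem:repair}. Moreover, the algorithm chooses the big angles
itself, whereas the linear system of \cite{haas} realizes any
prescribed pointed cpt of a Laman graph.

\begin{open}
Can the embedding be computed with $O(n\log n)$ operations, even when
the pointed cpt is prescribed?
\end{open}

\head{Acknowledgement of related ideas.} The fact that boundary
distance tables of unweighted planar graphs have few non-zero second
differences, which underlies \eqref{eq:additive}, was used for string
comparison by Tiskin \cite{tiskin} and for the compression of planar
metrics by Abboud, Gawrychowski, Mozes and Weimann \cite{agmw}.
Finishing a two-level division by table look-up is a standard device.

\end{document}
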